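# Symplectic singularities of Hamiltonian reductions, and Schwarz's conjecture on differential operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every irreducible component of every Hamiltonian reduction by a reductive group has symplectic singularities after normalization. Using the minimal model program, we deduce Schwarz's 1995 conjecture: for any smooth affine variety $M$ with an action of a reductive group $G$, the algebra $\operatorname{gr}D(M/\!/G)$ is finitely generated. We also prove the Kaledin–Lehn–Sorger conjecture on symplectic resolutions for all stable representations, and disprove it in general. Finally, we prove that $D(V/\!/G)$ is simple under an inequality on the weights of $V$.

## 1. Introduction

We work over $\mathbb C$. Varieties are irreducible, reductive groups may be disconnected, and resolutions are projective. Call a rational differential form on a variety *extendable* if it becomes regular on one, and hence every, resolution. A *symplectic variety* is a normal variety whose smooth locus carries an extendable symplectic form [Be].

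Let a reductive group $G$ act on an affine symplectic variety $X$, preserving the form, with equivariant moment map $\mu$. Write
$$X/\!/\!/G=\mu^{-1}(0)/\!/G,$$
with its reduced structure. It carries a Poisson bracket, and its irreducible components are Poisson subvarieties.

Yamagishi [Y] found all crepant resolutions of type A Slodowy slices by writing them as such reductions and applying the minimal model program. Bellamy, Craw and Schedler [BCS] extended this to quiver varieties. For general $G$, the first questions have remained open: is the reduction a symplectic variety, and when can it have a crepant resolution?

### Singularities

Kaledin, Lehn and Sorger conjectured that the components of $T^*V/\!/\!/G$ are symplectic varieties for every representation $V$ (see [T, Conj. 2.1]). Symplectic singularities are known for finite groups [Be], tori (see [Bel]), quiver varieties [BS1], and 3-large representations [HSS]. The best general result is that of Fu and Liu [FL], for cotangent bundles of 2-large actions. Largeness forces $\mu^{-1}(0)$ to be a normal complete intersection with finite generic stabilizers. We need no hypothesis on the action.

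**Theorem A.** *Let $Z$ be any irreducible closed Poisson subvariety of $X/\!/\!/G$, for example an irreducible component. Then the normalization of $Z$ is a symplectic variety, and its form induces the given bracket. In particular it has rational Gorenstein singularities.*

Normalization is needed in this generality, because some non-normal nilpotent orbit closures are Hamiltonian reductions of vector spaces [KP].

### Differential operators

Let $M$ be a smooth affine $G$-variety. Throughout the paper put
$$Q=M/\!/G,\qquad R=\mathbb C[Q],\qquad U=Q_{\rm reg},\qquad P=\Gamma(T^*U,\mathcal O)=\bigoplus_{k\ge0}\Gamma(U,S^kT_U).$$

**Theorem B.** *The algebra $P$ is finitely generated, and $\operatorname{Spec}P$ is a symplectic variety with terminal singularities.*

Let $D(Q)$ be Grothendieck's ring of differential operators, filtered by order. Schwarz [Sc] conjectured that $\operatorname{gr}D(Q)$ is always finitely generated. This was known for finite groups, tori [MV], the classical rings of invariants [LS], and 2-large actions [Sc]. For 2-large actions, Theorems B and C are in [FL].

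**Theorem C.** *The symbol map $\operatorname{gr}D(Q)\to P$ is an isomorphism. Hence Schwarz's conjecture holds, and $D(Q)$ is a finitely generated, left and right Noetherian algebra.*

### Crepant resolutions

Kaledin, Lehn and Sorger also conjectured that, for $G$ semisimple, $T^*V/\!/\!/G$ can have a symplectic resolution only if $V/\!/G$ is smooth (see [Bec, Conj. 1.1] and [FL, Conj. 1.5]). This was known for 2-large representations [BS2, FL]. The analogue for finite groups is due to Kaledin and Verbitsky. Recall that $V$ is *stable* if its general orbit is closed.

**Theorem D.**

1. *Let $V$ be a stable representation of a reductive group $G$ whose identity component is semisimple or trivial. If every component of $T^*V/\!/\!/G$ has a symplectic resolution, then $V/\!/G$ is smooth.*
2. *Stability cannot be dropped. For $G=SL_3\times SL_2$ and $V=\operatorname{Hom}(\mathbb C^2,\mathbb C^3)\oplus\mathfrak{sl}_2^{\oplus3}$, the reduction is a normal variety with a symplectic resolution, but $V/\!/G$ is singular.*

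### Simplicity

It is conjectured that $D(V/\!/G)$ is always a simple ring ([LS]; [SV, Conj. 1.1]). In characteristic zero this is known for special families, including finite groups, tori [MV], classical invariants [LS], and certain $SL_2$-invariants [VdB]. For a cocharacter $\beta$ of a maximal torus, put
$$\rho_V(\beta)=\sum_w\max(w(\beta),0),$$
where $w$ runs over the weights of $V$ with multiplicity.

**Theorem E.** *If $\rho_V(\beta)>\rho_{\mathfrak g}(\beta)$ for all $\beta\ne0$, then $D(V/\!/G)$ is simple. In particular, it is simple in the following cases:*

- *$G$ is connected semisimple and $V=\mathfrak g^{\oplus m}$ with $m\ge2$;*
- *$G=GL_n$ acts on $m\geq 2$ matrices by simultaneous conjugation;*
- *$G$ is a fixed connected simple group, $V^G=0$, and $V$ lies outside a finite list.*

We do not prove simplicity for all $V$. We also do not decide whether the components of $T^*V/\!/\!/G$ are always normal.

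### Results used

**(F1)** Symplectic varieties have canonical, rational Gorenstein singularities [Be]. They are terminal if and only if the singular locus has codimension at least four [N1]. At a general point of a codimension two singular stratum they are analytically $(\mathbb C^2/\Gamma)\times\mathbb C^{2n-2}$, with $\Gamma\subset SL_2$ finite [R].

**(F2)** The iterated singular loci of a symplectic variety stratify it by smooth symplectic Poisson subvarieties. The form of each stratum is extendable on its closure [K1]. A Poisson bracket on any variety extends to the normalization [K2].

**(F3)** An affine symplectic variety $Z$ has a crepant projective birational morphism $Y\to Z$ with $Y$ terminal and $\mathbb Q$-factorial. So does any crepant projective partial resolution of $Z$. For an effective divisor $\Delta$ on $Y$, the ring $\bigoplus_{m\geq 0}\Gamma(Y,m\Delta)$ is finitely generated, and the map from $Y$ to its Proj is a birational contraction. This is [BCHM, Cor. 1.4.3 and Thm. 1.2], the latter applied to $(Y,\epsilon\Delta)$.

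**(F4)** Suppose also that $Z$ has a contracting $\mathbb C^*$-action giving the form positive weight. If one such $Y$ is smooth, then all are [N2, N3].

Further results on quantization and $D$-modules are stated where they are used.

## 2. Proof of Theorem A

The first lemma is in the spirit of $h$-descent for differential forms [HJ].

**Lemma 2.1.** *Let $N$ be a reduced affine $G$-scheme of finite type, with quotient map $\pi$. Let $W\subset N$ be a closed $G^\circ$-stable subvariety, and put $Z=\pi(W)$. If $\alpha$ is a rational form on $Z$ and $\pi^*\alpha$ is extendable on $W$, then $\alpha$ is extendable on $Z$.*

*Proof.* We may assume $N=GW$, so that $N/\!/G=Z$. Let $Z'$ be an affine open subset of a resolution of $Z$. By the Reynolds operator,
$$(N\times_ZZ')/\!/G=Z'.$$
Let $W'\subset N\times_ZZ'$ be the strict transform of $W$. It is closed and $G^\circ$-stable, so its image in $Z'$ is closed. The image is also dense, so it is all of $Z'$.

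Resolving $W'$ gives a *surjective* morphism $h:W''\to Z'$ of smooth varieties. The form $h^*\alpha$ is regular, because $W''\to W$ is a birational morphism.

Let $E\subset Z'$ be a prime divisor. Some component $F$ of the divisor $h^{-1}(E)$ dominates $E$. Near a general point of $F$, choose analytic coordinates in which $E=\{z_1=0\}$ and
$$h(w_1,w_2,\dots)=(w_1^e,w_2,\dots,w_{\dim Z}).$$
If a coefficient of $\alpha$ had a pole of order $m\ge1$ along $E$, the corresponding coefficient of $h^*\alpha$ would have a pole of order at least $em-(e-1)\ge1$. Hence $\alpha$ is regular on $Z'$. ∎

Now let $\pi:\mu^{-1}(0)\to X/\!/\!/G$ be the quotient map, and let $Z$ be as in Theorem A.

**Step 1: the family of closed orbits.** The sets
$$N_d=\{x\in\pi^{-1}(Z):\dim Gx\le d\}$$
are closed and $G$-stable. Take $d$ minimal with $\pi(N_d)=Z$, and let $W$ be a component of $N_d$ dominating $Z$.

Over the dense open set $Z\setminus\pi(N_{d-1})$, all orbits in $N_d$ have dimension $d$. They are therefore closed, and each fibre of $N_d\to Z$ there is a single orbit. By generic smoothness, at a general point $w\in W$ we have
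$$K:=\ker\bigl(d\pi:T_wW\to T_{\pi(w)}Z\bigr)=\mathfrak g\cdot w .$$

Let $(S,\omega)$ be the stratum of $X$ containing the generic point of $W$. Take a resolution of $\overline S$ that is an isomorphism over $S$. Restricting to the strict transform of $W$ and using (F2) shows that $\omega|_W$ is extendable. Since $\mu$ vanishes on $W$, the space $K$ lies in the kernel of $\omega|_{T_wW}$.

**Step 2: Hamiltonian fields.** For $f\in\mathbb C[X]^G$, let $H_f$ be its Hamiltonian field on $S$, with the convention $\omega(v,H_f)=df(v)$.

This field kills $\mu$, and it preserves the ideal of $Z$ because $Z$ is Poisson. It also commutes with $\mathfrak g$, so its local flow preserves orbit dimensions. The flow therefore preserves $N_d\cap S$, and $H_f$ is tangent to $W$ at $w$. Moreover $d\pi(H_f)=H_{\bar f}$, where $\bar f$ is the function induced on $Z$.

Suppose $H_{\bar f}$ vanishes at $\pi(w)$. Then $H_f(w)\in K$, so $df$ vanishes on $T_wW$, and hence $d\bar f$ vanishes at $\pi(w)$. Thus the Poisson bivector of $Z$ is generically nondegenerate. Let $\alpha$ be its inverse, a closed rational 2-form.

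**Step 3: extension.** The fields $H_{\bar f}$ span $T_{\pi(w)}Z$. Hence $T_wW$ is spanned by $K$ and the vectors $H_f(w)$. Both $\pi^*\alpha$ and $\omega|_W$ have $K$ in their kernel, and for $v\in T_wW$,
$$(\pi^*\alpha)(v,H_f)=df(v)=\omega(v,H_f).$$
Therefore $\pi^*\alpha=\omega|_W$. By Lemma 2.1, $\alpha$ is extendable.

In particular, $\alpha$ is regular on the smooth locus of the normalization of $Z$. So is the Poisson bivector, by (F2). They are mutually inverse, so $\alpha$ is nondegenerate there. This proves Theorem A. ∎

## 3. Proof of Theorem B

Put $n=\dim Q$ and $\mathcal X=\operatorname{Spec}P$. Let $\pi:M\to Q$ and $q:\mathcal X\to Q$ be the natural maps. By construction $q^{-1}(U)=T^*U$.

### 3.1. A Poisson subvariety of the reduction

An invariant symmetric $k$-derivation of $\mathbb C[M]$ restricts to one of $R$. This defines a graded algebra homomorphism
$$\sigma:\mathbb C[T^*M]^G\to P,\qquad \sigma(s)(d_{\pi(y)}f)=s\bigl(d_y(f\circ\pi)\bigr).$$
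It is Poisson. Indeed, by reductivity invariant symbols lift to invariant differential operators on $M$, and restriction to $R$ preserves commutators.

The covectors $d(f\circ\pi)$ lie in $\mu^{-1}(0)$, so $\sigma$ factors through $\mathbb C[T^*M/\!/\!/G]$. Hence
$$Z_0=\operatorname{Spec}(\operatorname{im}\sigma)$$
is an irreducible closed Poisson subvariety of $T^*M/\!/\!/G$. By Theorem A, its normalization $Z$ is a symplectic variety.

Choose $0\neq f\in R$ such that $Q_f\subset U$ and $\pi$ is smooth over $Q_f$. There $T_M\to\pi^*T_Q$ is surjective. Taking invariants shows that every vector field on $Q_f$ lifts to an invariant vector field. Thus $(\operatorname{im}\sigma)_f=P_f$, and we obtain a birational Poisson morphism
$$T^*U\longrightarrow Z .$$
Write $\omega$ for the common symplectic form.

### 3.2. Finite generation

**Proposition 3.1.** *The scheme $\mathcal X$ is an affine open subset of a normal variety $Y_\Delta$ that is projective, birational and crepant over $Z$.*

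*Proof.* Choose $Y\to Z$ as in (F3). Every prime divisor of $T^*U$ has a centre on $Z$, and hence on $Y$. The form $\omega^n$ has order zero along it. Since $Y$ is terminal and $\omega^n$ trivializes $K_Y$, that divisor is a divisor on $Y$.

Let $\Delta$ be the sum of the finitely many prime divisors of $Y$ that do not arise in this way. By normality,
$$P=\Gamma(Y\setminus\Delta,\mathcal O)=\bigcup_{m\ge0}\Gamma(Y,m\Delta).$$
By (F3), the ring $\mathcal R=\bigoplus_m\Gamma(Y,m\Delta)$ is finitely generated. If $s\in\mathcal R_1$ is the constant function $1$, then $P=\mathcal R[s^{-1}]_0$. So $\mathcal X$ is an affine open subset of $Y_\Delta=\operatorname{Proj}\mathcal R$.

Every divisor on $Y_\Delta$ is a divisor on $Y$. Hence $\omega^n$ has neither zeros nor poles on $Y_\Delta$, and $Y_\Delta\to Z$ is crepant. ∎

It follows that $P$ is finitely generated and that $\mathcal X$ is a symplectic variety. The normal affine variety $\mathcal X$ has the same regular functions as its open subset $T^*U$, so
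$$\operatorname{codim}(\mathcal X\setminus T^*U)\ge2. \tag{1}$$

### 3.3. Terminality

**Lemma 3.2.** *Let $f,g$ be holomorphic functions on a holomorphic symplectic manifold of dimension $2n$. If their common zero set is a nonempty symplectic submanifold $S$ of codimension two, then $\{f,g\}\not\equiv0$.*

*Proof.* Suppose $\{f,g\}=0$, that is, $df\wedge dg\wedge\omega^{n-1}=0$.

In the product with $\mathbb P^1$, the hypersurface $\{bf=ag\}$ has pure dimension $2n$. It is therefore the closure of the graph of $[f:g]$, and it contains $S\times\mathbb P^1$. So its normalization has a prime divisor $F$ dominating a component of $S\times\mathbb P^1$.

Near a general point of $F$, the function $t=f/g$ is holomorphic, and $g=w^e$ for a local equation $w$ of $F$. Then
$$df\wedge dg=e\,w^{2e-1}\,dt\wedge dw .$$
It follows that $(dt\wedge\omega^{n-1})|_F=0$. But this form is the pullback, under a dominant map, of the nonzero top form $dt\wedge(\omega|_S)^{n-1}$. This is a contradiction. ∎

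The strata of $\mathcal X$ have even dimension. By (F1), it suffices to exclude a codimension two component $S$ of $\operatorname{Sing}\mathcal X$.

Such an $S$ lies in $q^{-1}(\operatorname{Sing}Q)$. By (1), we can choose $f,g\in R$ that vanish on $\operatorname{Sing}Q$ and have no common divisorial zero on $\mathcal X$. Near a general point of $S$, their common zero set is then $S$.

Pass to the local cover $\mathbb C^2\times\mathbb C^{2n-2}$ given by (F1). By Hartogs' theorem, $\omega$ extends to a $\Gamma$-invariant symplectic form there. The preimage of $S$ is the fixed locus of $\Gamma$, so it is symplectic. But $\{f,g\}=0$, since both functions come from the base of $T^*U$. This contradicts Lemma 3.2 and proves Theorem B. ∎

## 4. Proof of Theorem C

Since $Q$ is normal, $D(Q)=\Gamma(U,\mathcal D_U)$ as filtered algebras. So $\operatorname{gr}D(Q)$ embeds in $P$.

Say that a sheaf $\mathcal D$ of twisted differential operators (a TDO) on $U$ *lifts symbols* if $\Gamma(U,F_k\mathcal D)\to P_k$ is onto for every $k$. Let $\mathcal D_c$ be the TDO attached to $K_U^{c}$, for $c\in\mathbb C$. We must show that $\mathcal D_0$ lifts symbols.

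Put $X^\circ=\mathcal X_{\rm reg}$. By Theorem B, $\mathcal X$ is affine and Cohen–Macaulay, with singular locus of codimension at least four. Local cohomology gives
$$H^1(X^\circ,\mathcal O)=H^2(X^\circ,\mathcal O)=0. \tag{2}$$

The grading of $P$ defines a $\mathbb C^*$-action on $X^\circ$ under which $\omega$ has weight one. A *filtered quantization* of $X^\circ$ is a sheaf $\mathcal W$ of complete and separated $\mathbb Z$-filtered algebras on the $\mathbb C^*$-stable open sets, together with a graded Poisson isomorphism $\operatorname{gr}\mathcal W\cong\mathcal O$. We use two known results.

**(F5)** Under (2), there is a filtered quantization with a filtered anti-automorphism acting by $(-1)^k$ on $\operatorname{gr}_k$.

This is the canonical quantization of Bezrukavnikov and Kaledin [BK], which is graded and even by [Lo, §§2.2–2.3]. To match the conventions there, double the grading. A graded formal quantization $\mathcal W_h$ gives a filtered one by setting $F_k=(h^{-k}\mathcal W_h)^{\mathbb C^*}$.

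**(F6)** TDOs on $U$ are classified by the vector space $\mathbb H^2(U,\Omega^{\ge1})$. One has $[\mathcal D^{\rm op}]=c_1(K_U)-[\mathcal D]$ and $[L\otimes\mathcal D\otimes L^{-1}]=[\mathcal D]+c_1(L)$ [BB, §2].

**Step 1: $\mathcal D_{1/2}$ lifts symbols.** For any filtered quantization $\mathcal W$, put
$$\mathcal D_{\mathcal W}=q_*(\mathcal W|_{T^*U}).$$
The map $T^*U\to U$ is affine and the filtration is complete and separated. So $F_{-1}\mathcal D_{\mathcal W}=0$, and $\operatorname{gr}\mathcal D_{\mathcal W}=\operatorname{Sym}T_U$ as Poisson algebras. Thus $\mathcal D_{\mathcal W}$ is a TDO.

By (2), any element of $P_k$ lifts order by order to $\Gamma(X^\circ,F_k\mathcal W)$. Hence $\mathcal D_{\mathcal W}$ lifts symbols.

For $\mathcal W$ as in (F5), we have $\mathcal D_{\mathcal W}\cong\mathcal D_{\mathcal W}^{\rm op}$. By (F6), $\mathcal D_{\mathcal W}\cong\mathcal D_{1/2}$.

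**Step 2: $\mathcal D_{m+1/2}$ lifts symbols for all $m\in\mathbb Z$.** By (1), $q^*K_U^m$ extends to an equivariant line bundle $\mathcal L$ on $X^\circ$. On a cover by stable affine open sets, $\mathcal L$ is given by a cocycle of homogeneous units.

Lift this to a cocycle of units of $\mathcal W$, one order at a time. The obstructions lie in $H^2(X^\circ,\mathcal O)=0$. We obtain a locally free filtered right $\mathcal W$-module $\mathcal E$ with $\operatorname{gr}\mathcal E=\mathcal L$. Then $\mathcal W'=\mathcal End_{\mathcal W}(\mathcal E)$ is another filtered quantization.

The module $q_*(\mathcal E|_{T^*U})$ has $F_0=K_U^m$ and associated graded $K_U^m\otimes\operatorname{Sym}T_U$. It therefore equals $K_U^m\otimes\mathcal D_{1/2}$. Hence
$$\mathcal D_{\mathcal W'}\cong K_U^m\otimes\mathcal D_{1/2}\otimes K_U^{-m}=\mathcal D_{m+1/2},$$
and this TDO lifts symbols by Step 1.

**Step 3: interpolation.** The $\mathcal D_c$ form a family over $\mathbb C[t]$. It is glued from copies of $\mathcal D_U[t]$ by $v\mapsto v+t\,v(\log g_{ij})$, where $v$ is a vector field and the $g_{ij}$ are transition functions of $K_U$. Let $\mathcal F_k$ be its order filtration. Then $\mathcal F_k$ is $\mathbb C[t]$-torsion-free, and
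$$\mathcal F_k/\mathcal F_{k-1}=S^kT_U[t],\qquad \mathcal F_k/(t-c)\mathcal F_k=F_k\mathcal D_c .$$

We show by induction on $k$ that $\Gamma(\mathcal F_k)\to P_k[t]$ is onto. By the inductive hypothesis, for each $j<k$ the sequence
$$0\to H^1(U,\mathcal F_{j-1})\to H^1(U,\mathcal F_j)\to H^1(U,S^jT_U)[t]$$
is exact. Submodules of free $\mathbb C[t]$-modules are free, so $H^1(U,\mathcal F_{k-1})$ is free.

Let $\delta\in H^1(U,\mathcal F_{k-1})$ be the obstruction to lifting a given element of $P_k$. By Step 2, its image in $H^1(U,F_{k-1}\mathcal D_c)$ is zero for every $c\in\frac12+\mathbb Z$. So $\delta$ is divisible by $t-c$ for infinitely many $c$. In a free module this forces $\delta=0$, which completes the induction.

Setting $t=0$ gives $\operatorname{gr}D(Q)=P$. This algebra is finitely generated by Theorem B, and the remaining assertions follow by the usual filtered arguments. ∎

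## 5. Proof of Theorem D

**Part 1.** Apply §3 with $M=V$. By stability, there is a dense open set $Q_0\subset U$ over which $\pi$ is smooth and its fibres are single orbits. Over $Q_0$, the set $\mu^{-1}(0)$ equals $\pi^*T^*Q_0$. So $Z_0$ contains a nonempty open subset of $T^*V/\!/\!/G$, and is an irreducible component. By hypothesis, its normalization $Z$ has a crepant resolution.

Scaling $V\oplus V^*$ gives a contracting action on $Z$ under which $\omega$ has weight two. A $\mathbb Q$-factorial terminalization of $Y_\Delta$ is also one of $Z$, so it is smooth by (F4). By Proposition 3.1, $\mathcal X$ has a crepant resolution.

The ring $\mathbb C[V]^{G^\circ}$ is factorial, because $G^\circ$ is connected and has no nontrivial characters. Hence $\operatorname{Cl}(Q)$ is torsion. By (1),
$$\operatorname{Cl}(\mathcal X)=\operatorname{Cl}(T^*U)=\operatorname{Cl}(Q),$$
so $\mathcal X$ is $\mathbb Q$-factorial.

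Since $\mathcal X$ is terminal, its crepant resolution is small. Since it is $\mathbb Q$-factorial, that resolution is an isomorphism. Thus $\mathcal X$ is smooth. So is its $\mathbb C^*$-fixed scheme, which is $\operatorname{Spec}(P/P_{>0})=Q$. ∎

**Part 2.** The group $SL_3$ has a dense orbit in $\operatorname{Hom}(\mathbb C^2,\mathbb C^3)$, so $V/\!/G=\mathfrak{sl}_2^{\oplus3}/\!/SL_2$. This is the quotient of three vectors by $SO_3$. It is the singular hypersurface $\delta^2=\det(g_{ij})$ in $\mathbb C^7$, where $(g_{ij})$ is the Gram matrix.

Write a point of $T^*V$ as $(a,b,X_k,Y_k)$, with $a:\mathbb C^2\to\mathbb C^3$, $b:\mathbb C^3\to\mathbb C^2$, and $X_k,Y_k\in\mathfrak{sl}_2$ for $k=1,2,3$. The $SL_3$ moment map equation says that $ab$ is a scalar. Its rank is at most two, so $ab=0$.

The $SL_3$-invariants of $(a,b)$ are generated by the entries of $ba$. As $(a,b)$ varies with $ab=0$, the matrix $ba$ ranges over all nilpotent $2\times2$ matrices. Imposing the $SL_2$ equation gives, with reduced structures,
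$$T^*V/\!/\!/G=\Bigl\{(X_k,Y_k):\ \textstyle\sum_k[X_k,Y_k]\text{ is nilpotent}\Bigr\}/\!/SL_2 .$$

A traceless $2\times2$ matrix is nilpotent exactly when its rank is at most one. So the same variety is
$$\Bigl\{(X_k,Y_k,i,j):\ \textstyle\sum_k[X_k,Y_k]+ij=0\Bigr\}/\!/GL_2,\qquad i\in\mathbb C^2,\ j\in(\mathbb C^2)^*.$$
Here there are no new invariants, since $jwi=-\operatorname{tr}\bigl(w\sum_k[X_k,Y_k]\bigr)$ for any word $w$ in the matrices.

This is the Nakajima quiver variety for one vertex with three loops, dimension $2$ and framing $1$, with the flat factor $\mathbb C^6$ of traces removed. There is a simple representation: take an $\mathfrak{sl}_2$-triple, put $X_1=h$, $Y_1=e$, $X_2=f$ and $ij=-2e$, and set the other matrices to zero. Results of Crawley-Boevey and Nakajima, recalled in [BCS, §1.2], now show that this variety is irreducible and normal, and has a symplectic resolution. ∎

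## 6. Proof of Theorem E

The argument uses a kernel on $V\times V$, as in Hotta and Kashiwara's work on the adjoint representation [HK]. The integral estimate is of the kind used by Benoist and Kobayashi [BeK]. For semisimple $G$, our hypothesis is the "good or ugly" condition of Gaiotto and Witten [GW].

Put $S=\mathbb C[V]$ and $D=D(V)$. Let $e\in\operatorname{End}_{\mathbb C}(S)$ be the Reynolds operator.

**Proposition 6.1.** *If $\rho_V(\beta)>\rho_{\mathfrak g}(\beta)$ for all $\beta\neq 0$, then $DeD\subset\operatorname{End}_{\mathbb C}(S)$ is a semisimple $D$-bimodule.*

*Proof.* Put $Y=G\times V$, and define
$$a:Y\to V\times V,\qquad a(g,v)=(v,gv).$$
Let $\eta=dg\wedge dv$ be a product of left-invariant algebraic volume forms. Choose a smooth $\overline Y$, containing $Y$ as a dense open subset, such that $a$ extends to a projective morphism $\bar a:\overline Y\to V\times V$.

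*The form $\eta$ is regular on $\overline Y$.* A locally square-integrable meromorphic top form is holomorphic. So it suffices to prove
$$\int_G\operatorname{vol}(B\cap g^{-1}B)\,|dg|^2<\infty$$
for each ball $B$ centred at $0$, in a Hermitian norm invariant under a maximal compact subgroup.

Use the Cartan decomposition $g=k\exp(\beta)k'$. The Haar density is a constant multiple of
$$\prod_{\alpha>0}\sinh^2\alpha(\beta)\le \exp(2\rho_{\mathfrak g}(\beta)).$$
In weight coordinates, $B\cap\exp(-\beta)B$ lies in a polydisc with radii proportional to $\min(1,\exp(-w(\beta)))$. Its volume is therefore at most $C\exp(-2\rho_V(\beta))$.

The function $\rho_V-\rho_{\mathfrak g}$ is linear on the cones of a rational fan, and positive on nonzero lattice points. So it is at least $c\|\beta\|$ for some $c>0$, and the integral converges.

*The class of $\eta$ generates a semisimple module.* Let $H$ be the global sections of the right $D$-module $\mathcal H^0a_+K_Y$. Since $Y$ is affine, $H$ is the cokernel of the de Rham differential
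$$\Omega^{\dim Y-1}(Y)\otimes_{S\otimes S}D(V\times V)\longrightarrow\Omega^{\dim Y}(Y)\otimes_{S\otimes S}D(V\times V).$$
Let $u\in H$ be the class of $\eta\otimes1$.

As $\eta$ extends to $\overline Y$, the class $u$ lies in the image of $\Gamma(\mathcal H^0\bar a_+K_{\overline Y})$. That module is semisimple, by the decomposition theorem for projective morphisms from smooth varieties [BBD] and the Riemann–Hilbert correspondence. Hence $u\cdot D(V\times V)$ is semisimple.

*This module surjects onto $DeD$.* Let $\int_G:\mathbb C[G]\to\mathbb C$ be the normalized invariant functional. Given $\phi\eta\otimes\Theta$ and $h_2\in S$, the rule
$$L(h_1)=\int_G\phi\cdot a^*\bigl(\Theta(h_1\otimes h_2)\bigr)$$
defines an operator $L\in D$. Put $\Phi(\phi\eta\otimes\Theta)(h_2)=L^t(1)$, where $t$ denotes formal transpose.

Derivatives along invariant vector fields of $G$ are killed by $\int_G$. A derivative along $V$ gives $L=\partial_jL'$, for which $L^t(1)=0$. So $\Phi$ kills the image of the de Rham differential and descends to a map $H\to\operatorname{End}_{\mathbb C}(S)$. It satisfies
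$$\Phi\bigl(u\cdot(\Theta_1\otimes\Theta_2)\bigr)=\Theta_1^t\,e\,\Theta_2 .$$
Thus $DeD$ is a quotient of a semisimple module. ∎

Now let $I$ be a nonzero two-sided ideal of $D(Q)$. Taking repeated commutators with functions, we find $0\ne f\in I\cap R$. By Proposition 6.1, there is a bimodule projection
$$p:DeD\to DfeD .$$

The group $G\times G$ acts rationally on both spaces by left and right composition. Since $\mathfrak g$ acts through $D$, the map $p$ commutes with $G^\circ\times G^\circ$. After averaging over the component group, it commutes with $G\times G$. Then $p(e)$ is invariant, so
$$p(e)\in eDfeDe=(eDe)\,f\,(eDe).$$

Each element of $eDe$ acts on $R$ as a differential operator. So $p(e)=ze$ for some $z\in I$. Finally,
$$fe=p(fe)=f\,p(e)=fze .$$
Since $R$ is a domain, $z=1$. Hence $D(Q)$ is simple.

It remains to check the listed cases. For connected semisimple $G$, we have $\rho_V(\beta)=\frac12\sum_w|w(\beta)|$, and $\rho_{\mathfrak g}(\beta)>0$ for $\beta\ne0$. This gives the first case, and the second follows by replacing $GL_n$ with $PGL_n$.

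For $G$ simple, a suitable fixed norm satisfies
$$2\rho_V(\beta)\ge\Bigl(\sum_ww(\beta)^2\Bigr)^{1/2}=\sqrt{\ell(V)}\,\|\beta\|,$$
where $\ell(V)$ is the Dynkin index. So the inequality holds once $\ell(V)$ is large. Only finitely many representations with $V^G=0$ have index below a given bound. ∎
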